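\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\def\tri{\mathcal{T}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\lst{\mathbf{T}}
\DeclareMathOperator{\df}{def}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Canonical surfaces and complexity of Seifert fibred spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the complexity of every orientable Seifert fibred space with non-empty boundary, and hence of every torus knot complement: the upper bound of Fominykh and Wiest is sharp. We also prove the formula conjectured by Martelli and Petronio for closed spaces over the sphere with three exceptional fibres, not all of even order, and non-negative twisting number. The lower bounds come from averaging canonical surfaces over all characters of the first homology.
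\end{abstract}

\subjclass{57Q15, 57K30, 57K35}
\keywords{3--manifold, complexity, Seifert fibred space, torus knot, rational genus}
\maketitle

\section{Introduction}

The complexity $c(M)$ of a compact 3--manifold is the least number of true vertices in an almost simple spine \cite{Mat}. For closed, orientable, irreducible $M\neq S^3,\R P^3,L(3,1)$ it is the least number of tetrahedra in a triangulation.

Jaco, Rubinstein, Spreer and Tillmann \cite{JRST}, continuing \cite{JRT}, bound $c(M)$ from below as follows. A class in $H^1(M;\Z_2)$ has a canonical dual surface in any one-vertex triangulation. Its Euler characteristic is a sum of local terms, and is compared with the $\Z_2$--Thurston norm. This determines the complexity of several infinite families of Seifert fibred spaces. Nakamura \cite{Nak} obtained related bounds, and Ni and Wu \cite{NW2} estimated the norm by correction terms. Hobkirk \cite{Hob} extended canonical surfaces to odd orders, and Hobkirk and Spreer \cite{HS} used this to compute $c(L(3n,1))$. Lackenby and Purcell \cite{LP} determined the complexity of elliptic manifolds up to a constant factor.

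We apply the method of \cite{JRST} to all classes in $H^1(M;\R/\Z)$ at once. Seifert invariants $(p_i,q_i)$ are normalised by $0<q_i<p_i$, and $S(p,q)$ is the sum of the partial quotients of the regular continued fraction of $p/q$.

\subsection{Manifolds with boundary}

Fominykh and Wiest \cite{FW} proved that the right hand side below is an upper bound, and proposed it as the potential exact value for torus knot complements. Our first result settles the question in general.

\begin{theorem}\label{thm:boundary}
Let $M$ be a compact, connected, orientable Seifert fibred space with non-empty boundary and exceptional fibres $(p_1,q_1),\dots,(p_k,q_k)$. If $M$ is not a solid torus, then
$$c(M)=\sum_{i=1}^k\max\{S(p_i,q_i)-3,\,0\}.$$
\end{theorem}

\subsection{Closed manifolds}

Martelli and Petronio \cite{MP} gave upper bounds for closed Seifert fibred spaces and conjectured that they are sharp outside an explicit exceptional family. In their notation, $t$ is the twisting number and $t+\sum q_i/p_i$ is the Euler number.

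\begin{theorem}\label{thm:closed}
Let $M=(S^2,(p_1,q_1),(p_2,q_2),(p_3,q_3),t)$, where $t\ge0$ and the $p_i$ are not all even. Then
$$c(M)=S(p_1,q_1)+S(p_2,q_2)+S(p_3,q_3)+t-2.$$
\end{theorem}

Reversing orientation covers $t\le-3$. We do not treat $t\in\{-1,-2\}$, three even orders, or closed toroidal spaces.

\subsection{The underlying inequality}

Let $H=H_1(M;\Z)$ be finite and let $x\colon H\to\R/\Z$ be a character, with Bockstein $\hat x\in H^2(M;\Z)$. Using the Heegaard Floer correction terms, put
$$D(x)=\max_{\mathfrak s}\big(d(M,\mathfrak s+\hat x)-d(M,\mathfrak s)\big).$$
In \S\ref{subsec:average} we define a weighted sum $\Lambda$ over the characters.

\begin{theorem}\label{thm:main}
Let $M$ be closed, orientable, irreducible and non-Haken, with $c(M)\ge3$. Suppose $H$ has more than four elements, is generated by two elements, and has at most one element of order two. Then $\Lambda(D)\le c(M)+3$. Moreover, $\Lambda(D)\le c(M)+\frac52$ unless $M$ is a lens space, or fibres over $S^2$ with three exceptional fibres and null-homologous regular fibre.
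\end{theorem}

\begin{corollary}\label{cor:alt}
Suppose in addition that $M$ is the double branched cover of a link with a connected, reduced, alternating diagram with $N$ crossings. Then $c(M)\ge N-3$, and $c(M)\ge N-2$ outside the two exceptions.
\end{corollary}

For lens spaces this is the bound conjectured by Matveev \cite{Mat} and by Jaco and Rubinstein \cite{JR2}. We need it for Theorem~\ref{thm:boundary} and know no published proof, so we derive it along the way. It serves here only as an ingredient.

Several ideas are borrowed. Canonical surfaces, the bookkeeping of low degree edges and the use of 4--4 flips come from \cite{JRT,JRST}. Folded surfaces are due to Turaev \cite{Tur}, and their canonical form for odd order appears in \cite{Hob}. Swartz \cite{Swa} averaged Euler characteristics of dual surfaces within one $\Z_2$--class. Orientation vectors in \S\ref{subsec:alt} are used as by Greene \cite{Gre}. The treatment of parallel normal discs in \S\ref{sec:boundary} follows \cite{LP} and \cite{Mat}.

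\section{Preliminaries}

Until \S\ref{sec:boundary}, $M$ is as in Theorem~\ref{thm:main} and $\tri$ is a minimal triangulation with $n$ tetrahedra. Write $P$ for the dual spine and $G$ for the dual graph.

\subsection{Minimal triangulations}

By \cite{JR1}, $\tri$ is 0--efficient and has one vertex, hence $n+1$ edges. Moreover no edge bounds an embedded disc and no face is a cone. By \cite{JRT}, all edges have degree at least three, and each edge of degree three is the interior edge of a two-tetrahedron layered solid torus $\lst(1,3,4)$. The core edge of this solid torus has degree five in it. The interior edge is twice the core, and forms a pair of opposite edges of the first tetrahedron.

The \emph{label} of an oriented edge is its class in $H$. The edge is \emph{null} if its label is zero. A \emph{corner} of a face is an edge of the vertex link; it joins two ends of edges. Boundaries of faces are regarded as 1--chains up to sign.

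\begin{lemma}\label{lem:faces}
\begin{enumerate}
\item Two distinct faces have no corners with the same endpoints, provided that these endpoints lie on different edges or that one of the faces lies in two distinct tetrahedra.
\item Two distinct faces with the same boundary form an embedded separating torus, and no third face has this boundary.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Two such corners give a closed curve on the boundary of the ball $M\setminus P$. It crosses the singular graph at two points $y,y'$. Attach to $P$ a disc along this curve, dividing the ball in two. If the curve is embedded in $P$, this adds two vertices. A 2--cell crossed by the curve has a part which separates the two balls and contains $y$, $y'$ and an old vertex. Puncturing this part gives an almost simple spine with fewer than $n$ vertices, a contradiction.

Otherwise the curve runs over both sides of one 2--cell, and we may assume it crosses itself once. This adds three vertices. Two opposite quadrants at the crossing separate the balls. Either they contain $y$, $y'$ and an old vertex, or one contains $y$ and the vertices dual to both tetrahedra at the face through $y$. We may assume these tetrahedra are distinct. Counting the crossing, a puncture again removes four vertices.

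(2) As $H_2(M;\Z)=0$, the two faces separate $G$, so each lies in two distinct tetrahedra. There are no cones, so nothing cancels in their boundaries. By (1), the three edges must occur in different cyclic orders in the two faces. Hence the edges are distinct and the faces form a torus. There is no third cyclic order.
\end{proof}

A tetrahedron is \emph{layered on} one of its edges if the two faces containing that edge have the same boundary. The other two faces then also have the same boundary. The edge and its opposite are the \emph{diagonals}. The remaining four edges, the \emph{sides}, are identified in opposite pairs.

\subsection{Averaging}\label{subsec:average}

For $a\in H$, let $w_a(x)\in[0,\frac12]$ be the distance from $x(a)$ to $0$, and put $\beta_a=w_a(1-w_a)$. Let $H[k]$ be the $k$--torsion of $H$. With $\ell$ running over the primes dividing $|H|$, define
$$\nu(x)=\prod_{\ell\,:\,x(H[\ell])=0}\Big(1-\frac{|H[\ell]|}{\ell^2}\Big),\qquad
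\Lambda(f)=\frac{6}{|H|\prod_\ell(1-\ell^{-2})}\sum_x\nu(x)f(x).$$
Since $H$ has two generators, $\nu\ge0$. So $\Lambda$ preserves inequalities.

\begin{lemma}\label{lem:average}
If $a\ne0$, then $\Lambda(\beta_a)=1$. The pair $(\Lambda(w_a),\Lambda(w_a^2))$ equals $(2,1)$ if $a$ has order two, and $(\frac32,\frac12)$ if $a$ has larger order.
\end{lemma}

\begin{proof}
Let $a$ have order $m>1$. Expand $\nu$ as a sum over squarefree divisors $k$ of $|H|$. There are $|H|/|H[k]|$ characters vanishing on $H[k]$, and on them $\beta_a$ has mean $\frac16(1-\gcd(k,m)^2/m^2)$. Hence, with $\mu$ the M\"obius function,
$$\sum_x\nu(x)\beta_a(x)=\frac{|H|}{6}\sum_k\frac{\mu(k)}{k^2}\Big(1-\frac{\gcd(k,m)^2}{m^2}\Big).$$
The second term contributes a multiple of $\prod_\ell(1-\gcd(\ell,m)^2/\ell^2)=0$. For the rest use $w_a=2\beta_a-\frac12\beta_{2a}$ and $w_a^2=\beta_a-\frac12\beta_{2a}$.
\end{proof}

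\subsection{Weights}

An edge $e$ has the \emph{weight} $w_e$ and the function $\beta_e$ of its label. For a face $f$ and a tetrahedron $t$ put
$$W_f=\tfrac12\sum_{e\subset f}w_e,\qquad W_t=\max_{f\subset t}W_f,\qquad \theta_t=\tfrac12\sum_{e\subset t}w_e-W_t .$$
Let $G_u\subset G$ consist of the tetrahedra and faces of weight greater than $u$. Define a function on characters by
$$U=\sum_t\theta_t-\sum_ew_e+2\int_0^{1/2}b_0(G_u)\,du .$$

\begin{lemma}\label{lem:tet}
At least two faces of $t$ have weight $W_t$. Let $e=01$ and $e'=23$ be opposite edges of $t$. Let $W$ and $W'$ be the largest weights of faces containing $e$ and $e'$ respectively, and let $\sigma$ be the sum of the labels of $02$ and $13$. Then
\begin{equation}\label{eq:tet}
\theta_t+|W-W'|=\tfrac12\sum_{g\neq e,e'}\beta_g+\tfrac12(w_e^2+w_{e'}^2)-\tfrac12\beta_\sigma,
\end{equation}
where $g$ runs over the other four edges of $t$.
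\end{lemma}

\begin{proof}
A character places the four vertices on $\R/\Z$, up to rotation. After renumbering, they lift to $y_0\le y_1\le y_2\le y_3$ with gaps $a,b,c$ satisfying $a+b\le\frac12$ and $b+c\le\frac12$. Put $s=a+b+c$. The face weights are $a+b$, $b+c$ and twice $\min\{s,\frac12\}$, so $\theta_t=\frac12(a+2b+c)$.

For the pairs $\{01,23\}$, $\{02,13\}$ and $\{03,12\}$, the class $\sigma$ lifts, up to sign, to $a+2b+c$, $a+c$ and $|a-c|$. In each case the squared lengths of the other four edges sum to the squared lengths of $e$, $e'$ and $\sigma$. Now use $\beta=y-y^2$ for a lift $y\in[0,1]$. Both sides of \eqref{eq:tet} equal $\theta_t$ for the first two pairs, and $\min\{s,\frac12\}-\frac12|a-c|$ for the third.
\end{proof}

\section{Correction terms}

\subsection{Alternating links}\label{subsec:alt}

\begin{proposition}\label{pro:lower}
In the situation of Corollary~\ref{cor:alt}, $\Lambda(D)\ge N$.
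\end{proposition}

\begin{proof}
Take a Tait graph of the diagram. It has $N$ edges and no bridges. Orient its edges and choose a root. Let $\partial$ be the incidence matrix with the row of the root deleted, and put $A=\partial\partial^{T}$, of size $m$. By \cite[Theorem 3.4]{OS}, $H^2(M;\Z)=\Z^m/A\Z^m$, spin$^c$ structures are the classes of characteristic vectors $\kappa$ modulo $2A\Z^m$, and for one orientation of $M$,
$$d(M,\mathfrak s)=\max_{\kappa\in\mathfrak s}\tfrac14(m-\kappa^TA^{-1}\kappa).$$
For $\gamma\in\{\pm1\}^N$ the vector $\partial\gamma$ is characteristic. It realises this maximum, since $\gamma\cdot v+|v|^2\ge0$ for every integer vector $v$.

Write $\hat x=[A\phi]$ with $\phi\in[0,1)^m$, and put $y=\partial^T\phi\in(-1,1)^N$. As $\partial y$ is integral, integrality of flows gives $v\in\Z^N$ with $\partial v=\partial y$ and $v_j\in\{\lfloor y_j\rfloor,\lceil y_j\rceil\}$. Put $\epsilon_j=0$ if $v_j\neq0$. Otherwise choose $\epsilon_j=\pm1$ with $\epsilon_jy_j=|y_j|$. The spin$^c$ structures of $\partial(\epsilon\pm v)$ differ by $\hat x$, and their correction terms differ by $y\cdot\epsilon$. Since $y\cdot v=|y|^2$, and $D(x)=D(-x)$ by conjugation symmetry,
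$$D(x)\ge y\cdot\epsilon=\sum_j|y_j|(1-|y_j|).$$
Each $y_j$ modulo $1$ is a homomorphism in $x$, so equals $x(a_j)$ for some $a_j\in H$. It is non-trivial because an edge that is not a bridge has effective resistance strictly between $0$ and $1$. Thus $D\ge\sum\beta_{a_j}$, and Lemma~\ref{lem:average} applies.
\end{proof}

\subsection{The canonical surface of a character}

We use the following theorem of Ni and Wu \cite[Theorem 1.1]{NW1}. If a knot $K$ is dual to $\hat x$, and a rational Seifert surface $F$ wraps $m$ times around $K$, then $D(x)\le1-\chi(F)/m$.

\begin{proposition}\label{pro:upper}
$D\le U$.
\end{proposition}

\begin{proof}
Let $x$ have order $m>1$. Lift the values of $x$ on the edges to $[-\frac12,\frac12]$. Call a face \emph{singular} if the lifts around it sum to $\pm1$ rather than $0$. The singular faces form an oriented cycle in $G$. Resolving its 4--valent vertices gives a link $K$ dual to $\hat x$.

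Take a stack of $mw_e$ copies of the 2--cell of $P$ dual to $e$, co-oriented by the sign of the lift. At a non-singular face, the stacks of two edges join to form the stack of the longest edge. At a singular face, all $m$ sheets end on $K$. A tetrahedron has $k=0$, $2$ or $4$ singular faces, and we complete the surface inside it with discs.
\begin{itemize}
\item If $k=0$, there are $mW_t$ normal discs.
\item If $k=2$, then $m$ arcs join the two singular faces, so there are at least $m$ discs.
\item If $k=4$, two opposite edges have weight $0$ and the others $\frac12$. There are three families of $m/2$ discs.
\end{itemize}
In each case there are at least $m(W_t+k/4)$ discs. The result is an oriented surface $F$ wrapping $m$ times around each component of $K$. Counting cells gives
\begin{equation}\label{eq:euler}
-\chi(F)/m\le-\sum_ew_e+\sum_fW_f-\sum_tW_t=\sum_t\theta_t-\sum_ew_e .
\end{equation}
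No component of $F$ is closed, since it would have non-zero intersection number with an edge.

It remains to make $K$ connected. Form a graph $\Gamma$ whose nodes are the edges of $\tri$, with their weights, and the components of $K$, with weight $\frac12$. The \emph{leader} of a singular face is the component of $K$ through it. The leader of any other face is one of its longest edges. Thus the leader of $f$ has weight $W_f$. Join it to the edges of $f$.

Let $\Gamma_u$ be spanned by the nodes of weight greater than $u$. We claim that, within one tetrahedron, the leaders of the faces of weight greater than $u$ are connected in $\Gamma_u$. This is clear for $k=0$ and $k=4$. For $k=2$, let $013$ and $023$ be singular. The lifts on the edges other than $03$ are differences of real numbers $y_i$, and $|y_3-y_0|\ge\frac12$. If $12$ were the unique longest edge of $012$, then $y_0$ would lie strictly between $y_1$ and $y_2$. Then $13$ or $23$ would have length more than $\frac12$, which is impossible. So $012$, and likewise $123$, has a longest edge in a singular face. This proves the claim, and hence $b_0(\Gamma_u)\le b_0(G_u)$.

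Choose a spanning tree of $\Gamma$ that spans each component of each $\Gamma_u$, rooted at a component of $K$. We push fingers of this component along the tree. On reaching a 2--cell, we arrange that its whole stack ends on the finger. There are three kinds of step.
\begin{itemize}
\item If the weight does not increase, the sheets of the next stack already end on the knot. We push a finger into them by an isotopy, dragging the remaining sheets along.
\item If the weight increases from $w$ to $w'$ between two 2--cells, then $m(w'-w)$ further sheets run beside the finger. They are co-oriented oppositely to the dragged sheets. We join them to the outermost dragged sheets by nested tubes and push the finger on. This lowers $\chi$ by $2m(w'-w)$.
\item If a finger in a stack of weight $w$ reaches a new component of $K$, we take the band sum. This cuts $mw$ sheets along arcs and adds $m-mw$ bands, lowering $\chi$ by $2m(\frac12-w)$.
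\end{itemize}
We obtain a knot homologous to $K$, and a surface without closed components. The increase of $-\chi/m$ is twice the sum of the increases of weight along the tree. This is $2\int_0^{1/2}(b_0(\Gamma_u)-1)\,du$. Now apply the theorem of Ni and Wu to each component of the surface and use \eqref{eq:euler}.
\end{proof}

\section{The fundamental inequality}\label{sec:fund}

We must now bound $\Lambda(U)$. A null edge does not supply the term $-\Lambda(w_e)$, so most null edges are removed first.

\subsection{Pieces and regions}

A null edge $z$ is \emph{inner} if it is a pair of sides of a layered tetrahedron $\rho$ such that the other edges of $\rho$ are not null, and each of the two pairs of faces of $\rho$ is either glued together or glued to one tetrahedron layered on $z$. Let $Z$ be the set of null edges that are not inner. An edge of degree three in $Z$ lies in an $\lst(1,3,4)$ all of whose edges are in $Z$.

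Every face at an inner edge has two non-null edges. So each face has $0$, $1$ or $3$ edges in $Z$, and we call it \emph{full}, \emph{small} or \emph{empty} accordingly. A tetrahedron has \emph{type} $i\in\{0,1,2,3,6\}$ if $i$ of its edges are in $Z$. Let $n_i$ count those of type $i$.

Delete from $P$ the cells dual to $Z$, to empty faces and to tetrahedra of type 6. This leaves a simple polyhedron $P_Z$. It is connected. Otherwise $\pi_1(M)/\langle\!\langle Z\rangle\!\rangle$ would be a non-trivial free product, and $M$ would be Haken. It is not a closed surface, since $|H|>2$. All edges in a \emph{region} $R$ (a 2--stratum of $P_Z$) have the same label up to sign, and hence a common weight $w_R$.

Each component of the singular graph of $P_Z$ gives a \emph{piece} $Y$, made of tetrahedra of types 0 and 1 glued along full faces. Say $Y$ has $V$ tetrahedra of type 0 and $j$ of type 1. Flattening the latter, by collapsing their edges in $Z$, gives a closed oriented pseudo-manifold $Q$ with $V$ tetrahedra. Its edges correspond to boundary circles of regions. Let $E$ be their number, and put $\chi=E-V$. If $V>0$, then $\chi$ is at most the number of vertices of $Q$, with equality exactly when $Q$ is a manifold. If $V=0$, then $Q$ is a triangle together with a rotation, and $\chi\in\{1,3\}$.

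Define $\Phi(Q)$ by the formula for $U$, applied to $Q$. For $V=0$, put $\Phi=2W-\sum w_e$, where $W$ is the weight of the triangle. The \emph{defect} is
$$\df Q=\Lambda(\Phi(Q))-V-\tfrac92+\tfrac32\chi .$$

\begin{lemma}\label{lem:vertices}
If $Z\neq\emptyset$, then every piece has $j\ge1$ and $\chi\le j$. If $V>0$ and $\chi=j$, then $Q$ is a manifold with $j$ vertices.
\end{lemma}

\begin{proof}
As $G$ is connected, $j\ge1$. The $2j$ free faces of $Y$ form a closed surface, which meets every vertex of $Y$. The collapse turns these triangles into bigons, arranged in cyclic strips. Each strip becomes an edge of $Q$, and contains at least two bigons because there are no cones.

These edges form a graph containing all vertices of $Q$. A component arising from $i$ tetrahedra has at most $i$ edges. So it has at most $i$ vertices, unless it is a tree whose strips have two bigons each. In that case the two triangles at a leaf share a corner. They are distinct faces of $\tri$, since otherwise the leaf would close up to a vertex meeting no edge of $Z$. Each lies in two distinct tetrahedra, and this contradicts Lemma~\ref{lem:faces}(1).
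\end{proof}

A \emph{cap} is a piece with $j=1$. It is bounded by a torus, and its tetrahedron of type 1 is layered on an edge of $Z$.

A \emph{prism} is a piece with $V=0$ and $\chi=j=3$. It is a product of a triangle and a circle. Each of its three \emph{walls} is an annulus made of two small faces, bounded by edges in $Z$. The labels of the walls are non-zero and sum to zero, so at most one has order two.

\subsection{Adding up}

Let $B$ be the connected bipartite graph of pieces and regions, with one arc for each boundary circle of a region. Let $B'$ be obtained by contracting the arcs whose labels have order two, and put $r=b_1(B')$.

\begin{proposition}\label{pro:fund}
With $i$ running over the pieces,
\begin{equation}\label{eq:fund}
\Lambda(U)\le n+2+\sum_i\Big(\frac{1+\chi_i-j_i}{2}+\df Q_i\Big)-\frac12\sum_{z\in Z}(\deg z-4)-\frac{n_3}{2}-r .
\end{equation}
\end{proposition}

\begin{proof}
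For a tetrahedron of type 1, $\theta_t$ is half the total weight of its small faces. For types 2 and 3 it is this quantity minus $W_t$. Therefore
$$\sum_t\theta_t-\sum_ew_e=\sum_{\text{type }0}\theta_t-\sum_R\chi(R)w_R .$$
Write $\chi(R)=2-b_R-h_R$, where $b_R$ is the number of boundary circles and $h_R\ge0$.

Choose a spanning tree of $B$ containing a maximal forest of arcs of order two, and root it at a piece. Let $r_R$ count the arcs at $R$ outside the tree. For $u<w_R$, the region $R$ joins a component of $G_u$ in each of its children to one in its parent. These joins create no cycles, and every component of $G_u$ meets a piece. Hence
$$U\le\sum_i\Phi(Q_i)+\sum_R(2r_R+h_R)w_R .$$
Put $\omega=\sum_R(2r_R+h_R)$. By Lemma~\ref{lem:average} and the choice of tree, $\Lambda$ of the last sum is at most $2\omega-r$. Computing $\chi(P_Z)$ in two ways gives
$$2+\sum_i(\chi_i-2)-\omega=1-|Z|+\tfrac12n_3+n_6 .$$
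Substitute this for $\omega$, and use $\sum_i j_i=n_1$ and $\sum_{z\in Z}\deg z=n_1+2n_2+3n_3+6n_6$.
\end{proof}

\section{The defect of a piece}

\begin{proposition}\label{pro:defect}
Every piece has $\df Q\le0$. Moreover $\df Q\le-\frac12$ in each of the following cases:
\begin{enumerate}
\item $V>0$ and $\chi=j\ge2$;
\item $Z=\emptyset$ and $M$ is not a lens space.
\end{enumerate}
\end{proposition}

If $V=0$, then either $\chi=3$ and $\Phi=0$, or $\chi=1$ and $\Phi=2w_a$ with $a$ of order three. The defect is zero in both cases. So assume $V>0$.

\subsection{Splitting into blocks}

Suppose two faces $f,f'$ form a cut of the dual graph of $Q$. Then they have the same boundary in $Q$. If they contain no inner edge, nothing cancels, so they have the same three edges. We \emph{split} by cutting along $f$ and $f'$, and pairing the two free faces on each side so that equal edges correspond.

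This pairing may only be a bijection of edges, and not an affine gluing. That is enough to define the dual graph, the edges (as cycles of edges of tetrahedra), $\Phi$, $\chi$ and the defect. We first split along the tori at inner edges that have a tetrahedron of type 0 on both sides, using the pairing given by $\tri$. After that, inner edges occur only on loops of the dual graph.

We claim that splitting $X$ into $X'$ and $X''$ gives
$$\df X\le\df X'+\df X''.$$
First, if $u<W_f$, then $f$ and $f'$ lie in one component at level $u$. At an inner edge this holds because they are faces of one tetrahedron. Otherwise, an edge of $f$ of weight greater than $u$, or failing that the cycle of singular faces, gives a circulation at level $u$ in the dual graph of $Q$ that is non-zero on $f$. This connectivity persists under splitting. Hence the integral term for $X$ is the sum of those for $X'$ and $X''$, minus $2W_f$.

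Next, the edges of $X$ arise from those of $X'\sqcup X''$ by three reconnections, one for each edge of $f$. If each merges two edges, the defect is additive. Each additional edge $e$ of $X$ changes the defect by $\frac32-\Lambda(w_e)$, which is at most zero unless $e$ is null. But $f$ has at most one null edge, and reconnecting it first merges two edges. This proves the claim.

After all splittings we are left with \emph{blocks}. A block is either one tetrahedron with two loops, or has a loopless 4--edge-connected dual graph and no null edges. For the rest of this section, $V$, $E$ and $\chi$ refer to a block unless stated otherwise.

\subsection{Blocks with one tetrahedron}

Let $W$ and $W'$ be the weights of the two loops, and call the edge shared by the faces of a loop a diagonal. Then
$$\Phi=\big(\theta_t+|W-W'|\big)+W+W'-\sum_ew_e,\qquad \df=\Lambda(\Phi)-7+\tfrac32E .$$
Suppose there are no null edges. If there are also no edges of order two, \eqref{eq:tet} gives $\Lambda(\Phi)\le\frac52+\frac92-\frac32E$. A diagonal of order two is an edge of the block by itself. It adds $\frac12$ to the positive terms and $\frac12$ to $\sum\Lambda(w_e)$. Sides of order two add $\frac12$ in total to the positive terms, and at least $\frac12$ to $\sum\Lambda(w_e)$. So $\df\le0$.

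Now let $z$ be an inner edge, with tetrahedron $\rho$ whose other labels are $\pm a$. Suppose $k$ of the two pairs of faces of $\rho$ are loops in $Q$. The block of $\rho$ has $\Phi=k'w_a$ and $E=4-k'$ for some $k'\le k$. So its defect is at most $\frac k2-1$. The other $2-k$ pairs lead to blocks in which $z$ is a diagonal.

Such a block has defect $\frac12$ for each null diagonal. Indeed, with one null diagonal the formula above gives $\Lambda(\Phi)=\frac{15}2-\frac32E$. With two, $a$ has order two, $\Phi=w_a$ and $E=4$. Thus the blocks with null edges have total defect at most zero.

\subsection{Larger blocks}

A face has at most one edge of order two. Call a tetrahedron \emph{double} if it has two such edges; they are then opposite.

Suppose all tetrahedra are double. Then all faces and all $\theta_t$ have one common weight $W$, and $\Lambda(W)=\frac52$. So $\Phi=(V+2)W-\sum w_e$, and $\df=\frac12(1-E_2)$, where $E_2$ is the number of edges of order two. Call the block \emph{special} if $E_2=1$.

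Otherwise some face has no edge of order two, and its two tetrahedra $t_0,t_1$ are not double. The dual graph is 2--connected. So by \cite{LEC} the tetrahedra can be ordered from $t_0$ to $t_1$ in such a way that every other one has both an earlier and a later neighbour.

Let $m^-(t)$ be $W_t$ minus the largest weight of a face leading to an earlier tetrahedron, with $m^-(t_0)=W_{t_0}$. Define $m^+(t)$ symmetrically. Each component of $G_u$ has a first and a last tetrahedron, so
$$\Phi\le\sum_t\big(\theta_t+m^-(t)+m^+(t)\big)-\sum_ew_e .$$
We estimate $\Lambda$ of each summand using Lemma~\ref{lem:tet}.
\begin{itemize}
\item For $t_0$ and $t_1$, the summand is half the sum of the six edge weights. This gives $\frac92$, plus $\frac14$ if there is an edge of order two.
\item If the faces divide as one and three, it is half the sum of the weights of the three edges outside the single face. This gives at most $\frac52$.
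\item If they divide as two and two, it is \eqref{eq:tet}. This gives $\frac52$, plus $\frac14$ for each of $e,e'$ of order two, minus $\frac12$ if $\sigma\neq0$. If both have order two, then $\sigma\ne0$.
\end{itemize}
So a tetrahedron exceeds $\frac92$ or $\frac52$ respectively by at most $\frac14$. It does so only if it has exactly one edge $e$ of order two, and is a local minimum or maximum of the ordering around $e$. As $\Lambda(w_e)=\frac32+\frac12$, the edge $e$ pays for the first and the last tetrahedron around it.

Let $t$ be another local minimum with an excess. Then $\sigma=0$, so its two earlier faces have the same weight $W$, and they contain no edge of order two. When $x(e)=\frac12$, the whole cycle around $e$ has weight $\frac12$. So $t$ is never first in its component, and we may omit $m^-(t)=\frac12-W$.

Let $\Lambda'$ be the part of $\Lambda$ over these characters. Then $\Lambda'(1)=4\Lambda(\beta_e)=4$. For $a$ of order greater than two, $w_a+w_{a+e}=\frac12$ on these characters and $w_a=w_{a+e}$ on the others. Lemma~\ref{lem:average} then gives $\Lambda'(w_a)=1$. The omission therefore saves $\Lambda'(\frac12-W)=\frac12$, which covers the excess. Local maxima are treated alike. Hence
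$$\Lambda(\Phi)\le9+\tfrac52(V-2)-\tfrac32E,\qquad\text{that is,}\qquad\df\le-\tfrac12 .$$

We have shown that $\df Q\le0$, and that $\df Q\le-\frac12$ unless every block is special or has one tetrahedron. Suppose that every block is of these two kinds. We show that neither (1) nor (2) can hold.

\subsection{Case (1)}

By Lemma~\ref{lem:vertices}, $Q$ is a manifold with more than one vertex. Consider a block with one tetrahedron and non-null diagonals. Its four sides sum to zero as a chain in $Q$. Adjacent sides cannot cancel, so opposite sides do, and all four vertices coincide in $Q$. The same follows for the blocks with a null diagonal, since they share faces with such a tetrahedron. So some special block $X$ has more than one vertex.

The edge $e$ of order two in $X$ is then not a loop. Each face of $X$ consists of $e$, a loop, and a third edge. So the pairings in $X$ are affine gluings, and $X$ is cut off from $Q$ along pairs of triangles glued along their boundaries. Such a cut raises the total $\chi$ by three and the total number of vertices by at most three. Hence $X$ is again a manifold, and it has two vertices.

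The quadrilaterals disjoint from $e$ form a closed surface in $X$. Its complement is a neighbourhood of the arc $e$, which is a ball. So $X=\R P^3$, and the label of a loop has order at most two. But the loops have labels of larger order, a contradiction.

\subsection{Case (2)}

Here $Q=\tri$. If all blocks have one tetrahedron, then all tetrahedra are layered. By Lemma~\ref{lem:faces}(2) they form a chain, so $M$ is a lens space.

Otherwise let $X$ be a special block, with edge $e$ of order two, cut off along $k$ tori. The far side of such a torus has one more tetrahedron than interior edges. So $X$ has $V+k$ edges other than $e$, and their degrees in $X$ sum to $4V$. Edges lying on no torus have degree at least four, because an $\lst(1,3,4)$ splits into single tetrahedra. The others number at most $2k$ and have degree at least two. All these bounds must therefore be equalities.

If $k>0$, the two tetrahedra of $X$ at a torus are thus glued along two further faces. These faces share an edge of order two, which then has degree two in $\tri$. This is impossible.

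If $k=0$, the quadrilaterals disjoint from $e$ form a one-sided surface whose complement is a solid torus with core $e$. Then $e$ generates a subgroup of index two in $H$, so $|H|\le4$. This contradiction completes the proof of Proposition~\ref{pro:defect}.\qed

\section{Counting null edges}

In this section we prove Theorem~\ref{thm:main}. If $Z=\emptyset$, there is one piece, with $\chi=1$ and $j=0$. The theorem then follows from Propositions~\ref{pro:upper}, \ref{pro:fund} and \ref{pro:defect}. So assume $Z\neq\emptyset$.

By Lemma~\ref{lem:vertices} and Proposition~\ref{pro:defect}, caps and prisms contribute at most $\frac12$ each to the first sum in \eqref{eq:fund}. Other pieces contribute at most zero.

Let $z\in Z$ have degree at least four. Let $d^*(z)$ be its degree, minus the number of caps at $z$, minus the number of subcomplexes $\lst(1,3,4)$ with core edge $z$. Let $\pi(z)$ and $m(z)$ count its incidences with prisms and with tetrahedra of type 3. Charging each edge of degree three to its core edge, \eqref{eq:fund} becomes
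\begin{equation}\label{eq:count}
2(\Lambda(U)-n-2)\le\sum_z\delta(z)-2r,\qquad\delta(z)=4-d^*(z)+\frac{\pi(z)-m(z)}3 .
\end{equation}

\subsection{Edge flips}

Among the minimal triangulations, we choose $\tri$ to minimise, in this order, the number of null edges, the number of tetrahedra with exactly two null edges, and the number of caps.

\begin{lemma}\label{lem:flip}
If $z\in Z$ has degree four and meets a cap, then $Z=\{z\}$ and $z$ meets only one cap.
\end{lemma}

\begin{proof}
Let $\tau,\tau_1,\tau_3,\tau_2$ be the tetrahedra around $z$ in order, with $\tau$ in the cap. The tetrahedron $\tau$ contains $z$ only once. If $\tau_1=\tau_2$, then this tetrahedron is layered with $z$ as a pair of sides, and $\tau_3$ is layered on $z$. So $z$ is inner, which is false. If $\tau_3$ equals just one of $\tau_1,\tau_2$, then two faces of $\tau_3$ are glued together. Its other two faces have the same boundary as those of $\tau$ at $z$, contradicting Lemma~\ref{lem:faces}(2). So the four tetrahedra are distinct and form an octahedron, in which we may perform 4--4 flips.

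Relative to $z$, the equatorial vertices have labels $a,-a,b,b'$ with $a\ne0$. A flip removes a null edge unless $b=a$ and $b'=-a$. If then $2a=0$, a flip replaces four tetrahedra with two null edges by tetrahedra with three.

So $2a\ne0$, and a flip changes only the pieces containing a tetrahedron of the octahedron. If $3a\neq0$, no new tetrahedron is layered on the new axis, and the number of caps drops. Hence $a$ has order three, and each of the three axes meets a cap in the corresponding triangulation.

Name the vertices $A,A'$; $B,B'$; $C,C'$ according to their labels $0,a,2a$. Each of the three caps determines two adjacent faces of the octahedron. These are glued together, or they bound a subcomplex outside the octahedron with no edge in $Z$. The three pairs are therefore disjoint, and we may assume they meet along $BC$, $C'A$ and $A'B'$.

The boundary tori of the caps identify $CA$ with $A'B$, $AB'$ with $BC'$, and $B'C$ with $C'A'$. So the two remaining faces $AB'C$ and $BC'A'$ have the same corners. By Lemma~\ref{lem:faces}(1) they are glued together. This accounts for all of $\tri$. These two faces are not adjacent, so there is no further cap at $z$.
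\end{proof}

\subsection{Anchors}

An \emph{anchor} at $z\in Z$ is a cap at $z$, or a M\"obius band with boundary $z$ formed by gluing together the two faces of a wall of a prism. We thicken the latter to a solid torus. Call a submanifold of $M$ \emph{large} if it is not a solid torus and is bounded by a torus that lies in no ball.

\begin{lemma}\label{lem:anchor}
At most one edge of $Z$ has two anchors. If the three walls of a prism all bound anchors at one edge $z$, then $M$ fibres over $S^2$ with three exceptional fibres and regular fibre $z$.
\end{lemma}

\begin{proof}
A compressible torus in an irreducible manifold bounds a solid torus or lies in a ball. So the complement of a large submanifold is a solid torus. Applying the same fact inside this solid torus shows that there are no two disjoint large submanifolds.

The boundary of an anchor contains a non-null curve, so an anchor is large or a solid torus. In the second case $z$ winds at least twice around it, since $z$ is null and bounds no disc.

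Shrink the anchors slightly, so that they are disjoint. Two anchors at $z$ are joined by an annulus. It consists of a strip along $z$ and a disc near the vertex, which spans a circle in the vertex link running through the two anchors. For different edges these circles are disjoint, so the annuli can be chosen disjoint.

If both anchors are solid tori, a neighbourhood of them and the annulus fibres over a disc with two exceptional fibres. It is irreducible and contains a non-null curve, so it is large. Thus any two anchors at an edge yield a large submanifold, and the first statement follows.

For the second, each of the three anchors is disjoint from the large submanifold given by the other two. So all three are solid tori, and the fibration of the prism extends over them.
\end{proof}

Two caps are never consecutive around an edge, by Lemma~\ref{lem:faces}(2). So Lemmas~\ref{lem:flip} and \ref{lem:anchor} give $d^*(z)\ge4$ with at most one exception. We write $z_0$ for the edge with two anchors, or the edge in Lemma~\ref{lem:flip}, if there is one. Then $d^*(z_0)\ge3$.

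\subsection{Prisms}

Define $\delta^+$ as $\delta$, but with $\max\{4,d^*\}$ in place of $d^*$. Then $\sum\delta\le\sum\delta^++1$.

Call $z$ \emph{pure} if it meets a prism and all its faces are small. If $z$ meets no prism, then $\delta^+(z)\le0$. The same holds if $z$ meets a prism but is not pure, for then $m(z)\ge2$ and $d^*(z)\ge\pi(z)+2$. For pure $z$ with $\pi(z)=1,2,3,4,5$ we have respectively
$$\delta^+(z)\le\tfrac13,\ \tfrac23,\ 1,\ \tfrac43,\ \tfrac23,$$
and $\delta^+(z)\le0$ if $\pi(z)\ge6$.

The boundary of the 2--cell dual to a pure edge $z$ gives a closed walk $[z]$ in $B'$. Consider a relation $\sum c_z[z]=0$ in $H_1(B';\mathbb Q)$, with $c_z=0$ for edges that are not pure. A wall not of order two is an arc of $B'$. It is crossed only by the walks of its two boundary edges $z,z'$, so $c_z=\pm c_{z'}$. Each prism has at least two such walls.

Divide the edges meeting prisms into \emph{classes}, generated by the relation of meeting a common prism. The wall equations have at most one independent solution on each class, and none if the class has an edge that is not pure. So $r$ is at least the sum over the classes of the number of pure edges minus the number of independent solutions.

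It follows that a class with $k$ pure edges and no solution accounts for $2k$ in $2r$, which exceeds its share of $\sum\delta^+$. A class with a solution accounts for $2(k-1)$. This suffices if $k\ge3$. It suffices if $k=2$, because the two values of $\pi$ sum to a multiple of three. If $k=1$, it suffices unless the class has a single prism and $d^*(z)\le4$.

In this last case the walk crosses each wall once in each direction. So the two faces of each wall have the same boundary, and are glued together or form a separating torus. Outside caps, $z$ has only $d^*(z)-3$ incidences beyond the three walls. If $d^*(z)=4$, two walls bound anchors, so $z=z_0$ and $\delta(z)=1$. If $d^*(z)=3$, all three do, so $\delta(z)=2$ and $M$ is as in Lemma~\ref{lem:anchor}.

Altogether, the right hand side of \eqref{eq:count} is at most $2$. It is at most $1$ unless $M$ fibres over $S^2$ with three exceptional fibres and null-homologous regular fibre. With Proposition~\ref{pro:upper} this proves Theorem~\ref{thm:main}, and Proposition~\ref{pro:lower} then gives Corollary~\ref{cor:alt}.\qed

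\subsection{Proof of Theorem~\ref{thm:closed}}

The upper bound is in \cite[\S1]{MP}. The manifold is the double branched cover of an alternating Montesinos link with $\sum S(p_i,q_i)+t$ crossings. It is non-Haken and is not a lens space. The group $H$ has two generators and order $p_1p_2p_3(t+\sum q_i/p_i)>4$. It has at most one element of order two, because some $p_i$ is odd.

The only closed, orientable, irreducible manifold of complexity at most two that is neither $S^3$ nor a lens space is $S^3/Q_8$ \cite{Mat}, so $c(M)\ge3$. The fibration over $S^2$ with three exceptional fibres is unique. Its regular fibre has order $\operatorname{lcm}(p_1,p_2,p_3)(t+\sum q_i/p_i)\ge3$ in $H$. Now apply Corollary~\ref{cor:alt}.\qed

\section{Manifolds with boundary}\label{sec:boundary}

The lens space $L(p,q)$ is the double branched cover of a two-bridge link with $S(p,q)$ crossings. Corollary~\ref{cor:alt}, together with the list of manifolds of complexity at most two \cite{Mat}, gives $c(L(p,q))\ge S(p,q)-3$. In view of the upper bound in \cite{FW}, Theorem~\ref{thm:boundary} follows from the next result.

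\begin{proposition}\label{pro:cut}
If $M$ is as in Theorem~\ref{thm:boundary}, then $c(M)\ge\sum_ic(L(p_i,q_i))$.
\end{proposition}

We cut off the exceptional fibres by annuli that are twisted many times around the boundary. The twisting forces a regular fibre to appear in the non-singular part of the resulting spine, where it can be capped off without new vertices.

\begin{proof}
Only fibres with $p_i\ge4$ matter, and we ignore the others. Let $P$ be a minimal almost simple spine of $M$. Triangulate $P$ and consider the dual decomposition of $M$. It has a 3--cell for each vertex of $P$, a face for each edge, and an edge for each triangle. The faces and edges of a 3--cell form the link of its vertex, a graph that embeds in $K_4$.

\emph{Twisted annuli.} Choose disjoint arcs in the base, with ends on one boundary circle, each cutting off a disc with one cone point. Over them lie disjoint incompressible annuli $A_i$, cutting off disjoint fibred solid tori $N_i$. Put their boundaries in general position and fix them. Apply the $s$th power of a homeomorphism, supported in a collar and fixing $\partial M$, that covers the Dehn twist about the boundary circle.

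For different $s$, the projections of spanning arcs of $A_i$ are not homotopic rel endpoints in the base orbifold. Otherwise a loop around the cone point would commute with a non-zero power of the boundary loop. The orbifold group is a free product of cyclic groups, in which a non-trivial torsion element has finite centraliser. The boundary loop has infinite order because $M$ is not a solid torus.

For each $s$, isotope $\bigcup A_i$ rel boundary to meet the edges in as few points as possible, and then the faces in as few curves as possible. As usual, the annuli then meet each 3--cell in discs, each of which meets each edge at most once.

The number of discs meeting $\partial M$ is bounded independently of $s$. Every other disc follows an embedded cycle in the link, and discs following the same cycle are parallel. Call a disc of $A_i$ \emph{good} if it is disjoint from $\partial M$ and bounds, together with a parallel disc, a slab in $N_i$. The number of discs that are not good is bounded independently of $s$.

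Spanning arcs through a bounded number of discs project to only finitely many homotopy classes. So we can choose $s$ such that, for every $i$, the discs that are not good do not connect the two components of $\partial A_i$. The complement $O_i\subset A_i$ of these closed discs then contains a core curve $\gamma$ of $A_i$.

\emph{A fibre in the slabs.} Passing through the slabs defines a free involution $\iota$ of $O_i$. If $\iota$ preserved the component containing $\gamma$, the $I$--bundle over this component would be twisted. It would then contain a M\"obius band properly embedded in $N_i$ with boundary in $A_i$. This boundary would be a regular fibre, as $N_i$ contains no projective plane. That forces $p_i=2$.

So $\gamma$ and $\iota(\gamma)$ are disjoint. Take $\gamma$ disjoint from the edges and transverse to the faces. The two curves bound an annulus $X$ that is vertical in the slabs, and an annulus $A'\subset A_i$. Let $N'_i\subset N_i$ be the solid torus bounded by $X\cup A'$.

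Suppose the regular fibre is a longitude of $N_i'$. Then replacing $A'$ by $X$ is an isotopy rel boundary, and it creates no intersections with edges. Consider a strip between parallel arcs of a face that is crossed by $X$, and the part of it between an edge and the nearest crossing. If this part lies in $N_i'$, then $A'$ meets the edge and the replacement lowers the number of intersections. If not, the new annulus has an arc with both ends on that edge, so the number can be lowered afterwards. Both contradict minimality. Hence $N'_i$ is a fibred solid torus of type $(p_i,q_i)$.

\emph{Counting vertices.} The annuli cut the 3--cells into smaller cells. Those meeting $N'_i$ are slabs or lie in $N_i'$, so they are disjoint from $\partial M$. They are also bounded only by discs disjoint from $\partial M$, because $\gamma$ and $\iota(\gamma)$ separate the other discs of $A_i$ from $A'$.

Each disc separates its 3--cell. So a small cell meets each face and each edge of that 3--cell at most once, and its link is a subgraph of the original link. The polyhedron dual to the small cells of $N_i'$ is therefore almost simple. It has $N'_i$ as a regular neighbourhood, and meets $\partial N_i'$ in the core of $X$, which lies in its non-singular part.

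Attach a 2--handle along $X$ and add its core disc to the polyhedron. This gives an almost simple spine of the punctured lens space $L(p_i,q_i)$, with no new true vertices. A true vertex of this spine is a small cell whose link is the whole of $K_4$. Such a cell lies in a 3--cell dual to a true vertex of $P$. That 3--cell contains at most one such cell, since two would be separated by a cycle containing every edge of $K_4$. As the $N_i'$ are disjoint, the proposition follows.
\end{proof}

\section{Examples}

\textbf{Torus knots.} Let $a>b\ge2$ be coprime, and let $a'$ be the remainder of $a$ modulo $b$. The value of $S(p,q)$ is unchanged when $q$ is replaced by $\pm q^{\pm1}$ modulo $p$. So the complement of the torus knot $T(a,b)$ has complexity
$$\max\{S(a,b)-3,0\}+\max\{S(b,a')-3,0\}.$$
This equals $k-1$ for $T(2k+1,2)$, and $2k-5$ for $T(k+1,k)$ with $k\ge3$. For consecutive Fibonacci numbers with $k\ge4$, the complement of $T(F_{k+1},F_k)$ has complexity $2k-7$.

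\textbf{Small Seifert fibred spaces.} For $(S^2,(2k+1,1),(2m+1,1),(2n+1,1),1)$, Theorem~\ref{thm:closed} gives $2(k+m+n+1)$, in agreement with \cite{JRST}. It also applies when the $\Z_2$--Thurston norm gives no information. For example, $(S^2,(2,1),(3,1),(2k+1,1),t)$ has first homology of odd order, and has complexity $2k+t+4$ for all $k\ge1$ and $t\ge0$.

\begin{thebibliography}{99}
\bibitem{FW} E. Fominykh and B. Wiest, \emph{Upper bounds for the complexity of torus knot complements}, J. Knot Theory Ramifications 22 (2013); arXiv:1302.3863.
\bibitem{Gre} J. E. Greene, \emph{Lattices, graphs, and Conway mutation}, Invent. Math. 192 (2013), 717--750.
\bibitem{Hob} W. Hobkirk, \emph{$\Z_p$-folded surfaces and the $\Z_p$-Thurston norm}, arXiv:2610.09422.
\bibitem{HS} W. Hobkirk and J. Spreer, \emph{The complexity of $L(3n,1)$}, arXiv:2611.41185.
\bibitem{JR1} W. Jaco and J. H. Rubinstein, \emph{0-efficient triangulations of 3-manifolds}, J. Differential Geom. 65 (2003), 61--168.
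\bibitem{JR2} W. Jaco and J. H. Rubinstein, \emph{Layered-triangulations of 3-manifolds}, arXiv:math/0603601.
\bibitem{JRST} W. Jaco, J. H. Rubinstein, J. Spreer and S. Tillmann, \emph{$\Z_2$-Thurston norm and complexity of 3-manifolds, II}, Algebr. Geom. Topol. 20 (2020), 503--529.
\bibitem{JRT} W. Jaco, J. H. Rubinstein and S. Tillmann, \emph{Minimal triangulations for an infinite family of lens spaces}, J. Topol. 2 (2009), 157--180.
\bibitem{LP} M. Lackenby and J. S. Purcell, \emph{The triangulation complexity of elliptic and sol 3-manifolds}, arXiv:2212.04683.
\bibitem{LEC} A. Lempel, S. Even and I. Cederbaum, \emph{An algorithm for planarity testing of graphs}, in Theory of Graphs (Rome, 1966), Gordon and Breach, 1967, 215--232.
\bibitem{MP} B. Martelli and C. Petronio, \emph{Complexity of geometric three-manifolds}, Geom. Dedicata 108 (2004), 15--69.
\bibitem{Mat} S. Matveev, \emph{Algorithmic topology and classification of 3-manifolds}, 2nd ed., Springer, 2007.
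\bibitem{Nak} K. Nakamura, \emph{The complexity of prime 3-manifolds and the first $\Z/2\Z$-cohomology of small rank}, arXiv:1712.02607.
\bibitem{NW1} Y. Ni and Z. Wu, \emph{Heegaard Floer correction terms and rational genus bounds}, Adv. Math. 267 (2014), 360--380.
\bibitem{NW2} Y. Ni and Z. Wu, \emph{Correction terms, $\Z_2$-Thurston norm, and triangulations}, arXiv:1410.5342.
\bibitem{OS} P. Ozsv\'ath and Z. Szab\'o, \emph{On the Heegaard Floer homology of branched double-covers}, Adv. Math. 194 (2005), 1--33.
\bibitem{Swa} E. Swartz, \emph{The average dual surface of a cohomology class and minimal simplicial decompositions of infinitely many lens spaces}, arXiv:1310.1991.
\bibitem{Tur} V. Turaev, \emph{A function on the homology of 3-manifolds}, Algebr. Geom. Topol. 7 (2007), 135--156.
\end{thebibliography}

\end{document}
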